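# Ginzburg–Landau spirals in circular and spherical geometries: interaction, drift and persistence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how spiral waves of the complex Ginzburg–Landau equation with small twist move on simply connected surfaces. First, we prove the law of motion for any finite number of one-armed spirals that Aguareles, Chapman and Witelski derived formally. Second, we show that on surfaces of critical size this law conserves the rotation frequency and excludes collisions. Third, we compute the next order of the motion in a disk and find an explicit stability criterion: in a large disk with no-flux boundary, a spiral is driven to the centre and survives forever. The main tool is a blow-up argument over all length scales, combined with a time-averaged force balance at each tip.

## 1. Introduction

We study the complex Ginzburg–Landau equation
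$$\Psi_t=(1+i\eta)\Delta_{\mathcal M}\Psi+\lambda(1-|\Psi|^2-i\beta|\Psi|^2)\Psi \tag{1.1}$$
on a smooth oriented Riemannian surface $\mathcal M$ diffeomorphic to a closed disk or to the sphere. In the first case we impose Neumann boundary conditions. For $1+\eta\beta>0$, the substitution $\Psi=e^{-i\lambda\beta t}u$ and the new time $(1+\eta^2)t$ give
$$(1-i\eta)u_t=\Delta_{\mathcal M}u+\frac{1+iq}{\epsilon^2}(1-|u|^2)u,\qquad q=\frac{\beta-\eta}{1+\eta\beta},\quad \frac1{\epsilon^2}=\lambda\frac{1+\eta\beta}{1+\eta^2}. \tag{1.2}$$
Here $q$ is the *twist* and $\epsilon$ is the core radius. The zeros of $u$ are the spiral *tips*.

Rigorous work on these spirals has concentrated on rigidly rotating solutions. Dai [8] and Dai and Lappicy [9] constructed them on surfaces of revolution, with tips pinned at the poles; see also [11], and [1, 23] for the plane and large disks. Stability without symmetry constraints, the motion of tips and their possible annihilation are left open in [9]. The known stability information on the Neumann disk and the sphere is negative; see [24].

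For $q=0$, Neu's law of vortex motion [20] was proved by Lin [16] and by Jerrard and Soner [13]. It was extended to $\eta\ne0$ in [15, 17] and to surfaces in [7]. These proofs rely on the Ginzburg–Landau energy, which is not a Lyapunov function for $q\neq0$. The interaction of twisted spirals has been studied by formal asymptotics [5, 6, 22]. Aguareles, Chapman and Witelski [2, 3, 4] obtained laws for any number of spirals, at distances up to Hagan's length $\epsilon e^{\pi/2q}$ [12]. To our knowledge, none of these laws has been proved.

We now fix the setting. Let $U_0=f_0(r)e^{i\theta}$ be the planar vortex of degree one for $\epsilon=1$, $q=0$, and put
$$c_0=\lim_{r\to\infty}\Big(\frac1{2\pi}\int_{B_r}|\nabla U_0|^2-\log r\Big),\qquad L=\log\frac1\epsilon .$$
We fix $\eta\in\mathbb R$ and let $\epsilon,q\searrow0$ along a sequence such that
$$qL\to\sigma\in[0,\tfrac\pi2],\qquad \frac{\pi}{2q}-L-c_0\to\tau\in\mathbb R\cup\{+\infty\}. \tag{1.3}$$
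Up to subsequences, this covers all sizes $1/\epsilon\le Ce^{\pi/2q}$. We call the size *subcritical* if $\tau=\infty$. We call it *critical* if $\tau\in\mathbb R$, which forces $\sigma=\pi/2$.

A *configuration* $\mathbf a=(a_1,\dots,a_N)$ consists of distinct interior points with degrees $n_j=\pm1$, where $\sum n_j=0$ on the sphere. Near $a_j$ we use a holomorphic coordinate $x=re^{i\theta}$ centred at $a_j$, in which the metric is $m|dx|^2$ with $m=1+O(r^2)$. Tangent vectors are written as complex numbers. Each configuration has an *outer field* $\mathcal H$, which satisfies the Neumann condition and has regular parts $\mathcal R_j$.

* In the subcritical case, $\mathcal H$ is multivalued, $\Delta_{\mathcal M}\mathcal H=\Omega:=2\pi N\sin\sigma/|\mathcal M|$ off the tips, and
$$\mathcal H=n_j\theta\cos\sigma-\sin\sigma\log r+\mathcal R_j\quad\text{near }a_j .$$
This determines $\mathcal H$ up to a constant.
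* In the critical case, $\mathcal H>0$, $\Delta_{\mathcal M}\mathcal H=\Omega\mathcal H$ off the tips, and
$$\mathcal H=\mu_j(\tau-\log r+\mathcal R_j)\quad\text{near }a_j,\qquad \mu_j>0,\quad \mathcal R_j(a_j)=0 .$$
This determines $\Omega=\Omega(\mathbf a)>0$, and $\mathcal H$ up to a factor; see Subsection 2.2.

The law of motion is
$$\frac{da_j}{ds}=\mathcal V_j(\mathbf a):=-2i\,n_j\,\frac{\sigma}{\sin\sigma}\,\nabla\mathcal R_j(a_j), \tag{1.4}$$
with $\sigma/\sin\sigma=1$ for $\sigma=0$. For planar domains, the two cases are the near-field and far-field laws of [4].

Let $U_n$ be the spiral core of degree $n$ from Lemma 2.1 below. Put $\Gamma=1/(q+|\cos qL|)$, and let $\rho$ be $\epsilon$ plus the distance to the tips of a fixed configuration $\mathbf a^0$. Smooth initial data $u^0$ satisfying the boundary condition are *admissible* if $u^0=U_{n_j}e^{w}$ in fixed small disks around the tips, $u^0=e^w$ locally outside the disks of half the radius, and in both regions
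$$|\nabla w|+\rho|\nabla^2w|\le C_*\Gamma,\qquad |\operatorname{Re}w|\le C_*\epsilon^2\Gamma^2/\rho \tag{1.5}$$
for some fixed $C_*$. Such data are obtained by cutting off the cores and joining their phases. The number $\Gamma$ is the size of the phase gradient of the cores at unit distance. The initial phase need not be close to the one given by $\mathcal H$.

**Theorem 1.1. Law of Motion.** *Let $\mathbf a^*(s)$, $0\le s\le s_1$, solve (1.4) with $\mathbf a^*(0)=\mathbf a^0$. For admissible data and small $\epsilon$, the solution of (1.2) exists for $0\le t\le s_1L$. It has exactly $N$ zeros $a_j(t)$, which are nondegenerate and of degrees $n_j$, and*
$$\mathbf a(sL)\to\mathbf a^*(s)\quad\text{uniformly on }[0,s_1].$$
*At $t=sL$ with $s>0$, locally uniformly off the tips, $|u|\to1$ and*
$$\cos(qL)\nabla\arg u\to\nabla\mathcal H\ \text{ (subcritical)},\qquad q\nabla\arg u\to\nabla\log\mathcal H\ \text{ (critical)}.$$

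For two tips at distance $d$ on the unit sphere, the subcritical law gives $\cos(d/2)=\cos(d_0/2)e^{s\sigma\cot\sigma}$. The collision time therefore diverges as $\sigma\to\pi/2$. At the critical size there are no collisions at all on this time scale.

**Theorem 1.2. Absence of Annihilation.** *In the critical case, (1.4) conserves $\Omega(\mathbf a)$ and all its solutions are global. Hence Theorem 1.1 holds for every $s_1$. The distances between tips, and from tips to the boundary, have a positive lower bound independent of $s_1$.*

The quantity $\Omega/q$ is, to leading order, the common rotation frequency of the spirals in (1.2). In a disk, Theorem 1.2 says that a single tip moves on a circle. Its fate is decided at the next order. With the modified Bessel functions $I_k,K_k$ and Euler's constant $\gamma_E$, define $\kappa>0$ and $D(\kappa)$ by
$$\tau=\frac{K_1}{I_1}-\log\frac\kappa2-\gamma_E,\qquad D(\kappa)=\frac{\kappa}{I_1I_1'}\left[\frac{(\kappa^2-1)I_1}{\kappa^3I_1'}+\frac{\kappa^2+1}{2\kappa^2I_1'^2}-\frac12\right],$$
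where all Bessel functions are evaluated at $\kappa$. Larger $\kappa$ means a larger disk, measured in core radii.

**Theorem 1.3. Persistent Spirals in the Disk.** *Let $\mathcal M$ be the unit disk, $\eta=0$, $N=1$ and $\tau\in\mathbb R$. There is a continuous function $\mathcal D(\varrho)=D(\kappa)\varrho^2+o(\varrho^2)$ on $[0,1)$ such that, for admissible data,*
$$|a(t+1/q)|^2-|a(t)|^2=2q\big(\mathcal D(|a(t)|)+o(1)\big) \tag{1.6}$$
*uniformly in $t\ge1/q$, as long as the tip stays in a fixed compact subset of the open disk. Moreover, there is $\varrho_1>0$ with the following properties for $|a^0|<\varrho_1$ and small $\epsilon$.*

1. *If $D(\kappa)<0$, in particular if $\kappa\ge3$, the solution has exactly one zero for all $t\ge0$, and $\limsup_{t\to\infty}|a(t)|\to0$ as $\epsilon\to0$.*
2. *If $D(\kappa)>0$, in particular if $\kappa\le1$, and $a^0\ne0$, the tip reaches $|a|=\varrho_1$ in time $O(q^{-2})$.*

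In contrast, for $q=0$ every nonconstant equilibrium in a convex Neumann domain is unstable [14]. Theorem 1.3 concerns the position of the tip. We do not prove convergence to an exactly rotating wave, and we do not treat twists of order one.

The Cole–Hopf description of the phase, including its first angular harmonic near a tip, comes from the formal theory [3, 4, 12]. Proving estimates by rescaling and Liouville theorems is a classical method; see [25]. We combine the two as follows. The tips are first assumed to be only Hölder continuous in time. Averaging the equation in time, with Young's integral inequality [26], then shows that they are slower than assumed by a logarithmic factor. This gain replaces the missing energy inequality.

In Section 2 we deduce the theorems from three lemmata. These are proved in Section 3.

## 2. Proof of Theorems

We begin with the core. Its bounds are uniform in $\epsilon$ and $q$.

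**Lemma 2.1. Spiral Core.** *There are numbers $c_q\to c_0$ with the following property. Put*
$$\vartheta(r)=q\big(\log(r/\epsilon)+c_q\big),\qquad g(r)=\cos\vartheta(r).$$
*On the flat disk $\{\vartheta\le\pi/2-q\}$, equation (1.2) has equilibria $U_n=f(r/\epsilon)e^{i\Phi(r/\epsilon)+in\theta}$, $n=\pm1$, where $f,\Phi$ depend only on $q$. We have $U_1(\epsilon\,\cdot)\to U_0$ in $C^\infty_{\rm loc}$, and for $r\ge\epsilon/2$*
$$|\log f|\le\frac{C\epsilon^2}{r^2g^2},\quad \nabla\log U_n=\frac ir(ne_\theta-\tan\vartheta\,e_r)+O\Big(\frac\epsilon{r^2}\Big),\quad |\nabla^2\log U_n|\le\frac C{r^2g}. \tag{2.1}$$

Fix a compact neighbourhood $\mathcal K$ of $\mathbf a^0$ in the space of configurations. We assume that all its tips lie in the domain of one conformal coordinate $z$, with metric $e^{2\varphi}|dz|^2$. This is no restriction in Theorem 1.1, because finitely many smooth curves miss a point of the sphere. At a tip $a$ we use
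$$x=e^{\varphi(a)}\big[(z-a)+\varphi_z(a)(z-a)^2\big].$$
Choose $r_0$ small, so that the disks $r\le8r_0$ are disjoint and interior, and $\tau-\log(8r_0)\ge2$.

With $\tau_\epsilon=\pi/(2q)-L-c_q$ we have $g=\sin(q(\tau_\epsilon-\log r))$. Hence, for $\epsilon\le r\le8r_0$,
$$\frac qg\le C,\qquad \frac1g\le C\log\frac{2r}\epsilon,\qquad \Gamma g\le C\log\frac1r,\qquad \Gamma\asymp\frac1{g(r_0)}. \tag{2.2}$$
Moreover $|rg'|\le q$, and $q/g\to0$ if $r\to0$ or $\tau=\infty$.

For complex-valued $W$ we write
$$\mathcal PW=\operatorname{Im}W-q\operatorname{Re}W,\qquad [W]=|\nabla W|+\epsilon^{-1}|\operatorname{Re}W| .$$
Since $\mathcal P(1+iq)=0$, the phase $\chi=\mathcal P\log u$ satisfies
$$(1-q\eta)\chi_t=\Delta_{\mathcal M}\chi+q|\nabla\chi|^2+(1+q^2)\big(\eta\partial_t+(2\nabla\chi+q\nabla\log|u|)\cdot\nabla\big)\log|u| . \tag{2.3}$$

We treat one tip at a time, drop its index, and take $n=1$ and $U=U_1$. The case $n=-1$ follows by reflection. In the coordinate at the zero $a(t)$ put
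$$v=e^{-i\gamma(t)}u,\qquad w=\log(v/U),$$
where $\gamma(t)$ is chosen so that $w$ is real at $x=\epsilon$. Fix $\alpha=7/8$. The basic bounds are
$$\begin{aligned}
|\nabla(v-U)|&\le M\epsilon^{\alpha-1} &&\text{for } r\le\epsilon,\\
[w]&\le Mr^{\alpha-1}/g(r) &&\text{for }\epsilon\le r\le r_0,\\
[\log u]&\le M/g(r_0)&&\text{outside the disks } r<r_0,\\
|a(t)-a(t')|&\le(\epsilon^2+|t-t'|)^{(1+\alpha)/2}&&\text{for }|t-t'|\le1 .
\end{aligned} \tag{2.4}$$
For small $\epsilon$ they imply that the tips are the only zeros and are nondegenerate.

Define $b(t)$ by $db=e^{\varphi(a)}da$, so that $\dot b$ is the velocity in the coordinate $x$. Let $|\cdot|_\delta$ denote the Hölder seminorm in time, on intervals of length at most one. Young's inequality [26] states that, for $\delta+\delta'>1$,
$$\Big|\int_{t'}^t(A-A(t'))\,da\Big|\le C|A|_\delta|a|_{\delta'}|t-t'|^{\delta+\delta'}. \tag{2.5}$$

**Lemma 2.2. Persistence.** *There is $M$ such that, for small $\epsilon$, the solution exists and satisfies (2.4) up to the first time $T\le\infty$ at which $\mathbf a(t)$ reaches $\partial\mathcal K$. On this time interval:*

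1. *$|\log|u||+|\nabla\log|u||\le\epsilon^{2/3}$ at distance at least $L^{-4}$ from the tips.*
2. *$|a|_\delta+|b|_\delta\le C_\delta/L$ for every $\delta<15/16$.*
3. *If $t_\epsilon\to\infty$ and $\mathbf a(t_\epsilon)\to\mathbf a$, then $g(r_0)\chi(\cdot,t_\epsilon+s)\to\mathcal H+\Omega s$ in the subcritical case, and $q\chi(\cdot,t_\epsilon+s)\to\log\mathcal H+\Omega s$ in the critical case. The convergence holds modulo constants, with spatial gradients, locally uniformly off the tips and in $s\le0$.*

The force on a tip is measured by the first harmonic of the phase:
$$Y(r,t)=\frac{g(r)}\pi\int_0^{2\pi}\mathcal Pw\;e^{i\theta}d\theta,\qquad p=Y_r+(1+iq)\frac Yr .$$
By (2.4), $|p|\le Cr^{\alpha-1}$.

**Lemma 2.3. Force Balance.** *Assume (2.4) and $\mathbf a(t)\in\mathcal K$ on $[0,T]$. Let $R\le r_0$ with $R/\epsilon$ large, and let $\zeta\in C_c^\infty(\epsilon^2,T)$ with $\|\zeta\|_{L^1}\le1$. Put*
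$$V=\int\zeta\,db,\qquad E=R^{2\alpha-1}+\|\zeta'\|_{L^1}R^{1+\alpha}+(\epsilon/R)^{1/3}R^{\alpha-1}.$$
*Then*
$$\Big|\int\zeta(t)p(R,t)\,dt-i(1-q\eta)\frac{\sin\vartheta(R)}qV\Big|\le C(|V|+E), \tag{2.6}$$
*with $C$ independent of $\epsilon,R,\zeta$. If $\eta=0$, $R/\epsilon\to\infty$, $V=O(q)$ and $E=o(q)$, then the left side is $o(q)$.*

### 2.1 Law of motion

We prove Theorem 1.1. Let $\mathcal K$ be a neighbourhood of the trajectory $\mathbf a^*$. Take $t_\epsilon\le T$ with $t_\epsilon\to\infty$ and $\mathbf a(t_\epsilon)\to\mathbf a$. Apply (2.6) with fixed $R$ and $\zeta(t)=\zeta_0(t-t_\epsilon)$, where $0\le\zeta_0\in C_c^\infty(-1,0)$ has integral one.

By Lemma 2.2, $V=O(1/L)$. Modulo radial functions, $g\mathcal Pw$ converges in $C^1$ near $r=R$ to
$$\mathcal R\qquad\text{or}\qquad(\tau-\log r)\log\Big(1+\frac{\mathcal R}{\tau-\log r}\Big),$$
in the subcritical and critical case respectively. Both gradients tend to $\nabla\mathcal R(a)$ as $r\to0$. Hence the limit of $p(R,t)$ tends to $2\nabla\mathcal R(a)$ as $R\to0$. Also $\sin\vartheta(R)/(qL)\to\sin\sigma/\sigma$ and $\limsup E\le CR^{3/4}$. Letting first $\epsilon\to0$ and then $R\to0$, we obtain $LV\to\mathcal V(\mathbf a)$.

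By (2.5) and Lemma 2.2(2), $\int\zeta\,da=e^{-\varphi(a(t_\epsilon))}V+O(L^{-2})$. Since $\zeta_0$ is arbitrary, the Hölder bounds give
$$L\big(\mathbf a(t_\epsilon+s)-\mathbf a(t_\epsilon)\big)\to s\,\mathcal V(\mathbf a)\quad\text{in }C^{11/12}[-1,0]. \tag{2.7}$$
Thus $\mathbf a(t)-\mathbf a(t-1)=L^{-1}(\mathcal V(\mathbf a(t))+o(1))$ uniformly for $\sqrt L\le t\le T$. The displacement before time $\sqrt L$ is $o(1)$. The discrete Grönwall inequality gives $\mathbf a(t)-\mathbf a^*(t/L)\to0$ for $t\le\min(T,s_1L)$. Hence $T>s_1L$. The remaining assertions follow from Lemma 2.2. ∎

### 2.2 Conservation of the frequency

We construct the critical outer field and prove Theorem 1.2. Let $G_\Omega>0$ be the Neumann Green function, $(\Omega-\Delta_{\mathcal M})G_\Omega=2\pi\delta$. Let $\mathsf G$ be the symmetric matrix with entries $G_\Omega(a_j,a_k)$ for $j\neq k$ and diagonal entries $\lim_{r\to0}(G_\Omega(\cdot,a_j)+\log r)$. The conditions on $\mathcal H$ say that
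$$\mathcal H=\sum_k\mu_kG_\Omega(\cdot,a_k),\qquad \mathsf G\mu=\tau\mu,\qquad\mu_k>0 .$$
By the Perron–Frobenius theorem, $\tau$ must be the largest eigenvalue of $\mathsf G$, which is simple. The derivative $\partial_\Omega\mathsf G$ is $-1/2\pi$ times the Gram matrix of the functions $G_\Omega(\cdot,a_k)$. So this eigenvalue decreases strictly, from $+\infty$ at $\Omega=0$ to $-\infty$ at $\Omega=\infty$. Hence $\Omega(\mathbf a)$ is well defined and smooth.

Differentiating the eigenvalue relation in $a_j$ gives $2\mu_j^2\nabla\mathcal R_j(a_j)=\|\mathcal H\|_{L^2}^2\nabla_{a_j}\Omega/2\pi$. Therefore
$$\mathcal V_j=-i\,n_j\frac{\|\mathcal H\|_{L^2}^2}{4\mu_j^2}\nabla_{a_j}\Omega ,$$
and $\Omega$ is conserved. On a level set of $\Omega$ we have $\mathsf G_{jj}\le\tau$ and $\mathsf G_{jk}+\frac12(\mathsf G_{jj}+\mathsf G_{kk})\le\tau$. The diagonal entries are bounded below and tend to $+\infty$ at a Neumann boundary. The entry $\mathsf G_{jk}$ tends to $+\infty$ at a collision. So the level sets are compact. ∎

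### 2.3 Drift in the disk

We prove Theorem 1.3. Here $x=z-a$, $b=a$, and $\mathcal K$ is a closed disk about the origin. We define $\mathcal H,\Omega$ with $\tau_\epsilon$ in place of $\tau$, and normalize $\mu_1=1$. By symmetry, $\nabla\mathcal R(a)=\omega a/2$ with real $\omega=\omega(|a|)$. Put $c=ia$. Then (2.7) says that, for $t\to\infty$,
$$da=-q\omega c\,dt+d\tilde a,\qquad|\tilde a|_{11/12}=o(q). \tag{2.8}$$
In particular the $C^{11/12}$ seminorm of $|a|^2$ is $o(q)$.

Put $R=q^2$, and let $\theta,\mathcal H,\Omega$ refer to the moving tip. Define
$$H=e^{q(\chi-\theta)-\phi(t)},\qquad\langle S\rangle=\int_{r>R}SH,\qquad Z=\log(H/\mathcal H),$$
where $\phi(t)$ is fixed by $\langle\mathcal H\rangle=\int_{r>R}\mathcal H^2$. Let $\|\cdot\|$ be the $C^{1/8}$ norm in time, taken at fixed $x$ near the tip and at fixed $z$ away from it.

*Step 1: rate of convergence.* We claim that for $r\ge R$ and $t\ge1/(2q)$,
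$$|\nabla Z|\le Cqr^{-2/3},\qquad\|\nabla Z\|\le Cqr^{-11/12},\qquad\|Z\|\le Cq. \tag{2.9}$$
By (2.1) and (2.4), for $r\ge q^{5/2}$,
$$r^{2/3}|\nabla Z|\le C\big(r^{13/24}+q^2r^{-1/3}\log(4/r)\big).$$
This is bounded, and it is $o(q)$ for $r\le q^2$. Let $c_1$ be the decay rate in Lemma 3.2(4). Suppose that
$$\sup\ r^{2/3}|\nabla Z|\big/\big(q+e^{-c_1t/2}\big)\to\infty,$$
the supremum being over $r\ge q^{5/2}$ and $t\le T$. Pick a point, at radius $r_\epsilon$ and time $t_\epsilon$, where half the supremum is exceeded. Let $A_\epsilon$ be the value of $r^{2/3}|\nabla Z|$ there. Then $r_\epsilon\ge q^2$, $t_\epsilon\to\infty$ and $A_\epsilon/q\to\infty$. By Lemma 2.2(3), $A_\epsilon\to0$.

Let $\tilde Z=q(\chi-\theta)-\log\mathcal H-\Omega t$, with the tip frozen at $a(t_\epsilon)$. For $|t-t_\epsilon|=O(r^2)$, Lemma 2.2(2) gives $|\nabla\tilde Z-\nabla Z|\le Cqr^{-1/6}$. By (2.3) and Lemma 2.2(1),
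$$\tilde Z_t=\Delta\tilde Z+\big(2\nabla\log\mathcal H+2q\nabla\theta+\nabla\tilde Z\big)\cdot\nabla\tilde Z+O(qr^{-5/3}),\qquad\partial_{\mathbf n}\tilde Z=-q\,\partial_{\mathbf n}\theta . \tag{2.10}$$
Subtract a constant from $\tilde Z$, divide by $A_\epsilon r_\epsilon^{1/3}$, and rescale parabolically by $r_\epsilon$ if $r_\epsilon\to0$. Parabolic estimates give a limit with nonzero gradient. If $r_\epsilon\to0$, this contradicts Lemma 3.2(3). Otherwise the limit solves the equation in Lemma 3.2(4) for $t\le0$ and grows at most like $e^{c_1|t|/2}$. It is then constant, which is again a contradiction.

This proves the first bound in (2.9). Parabolic estimates for (2.10) give the second. The third follows by integration and the choice of $\phi$.

*Step 2: a duality identity.* Put $\nabla_*=\nabla-q\nabla\theta$. By (2.3),
$$H_t+\dot\phi H=(\nabla+q\nabla\theta)^2H+q(\dot a\cdot\nabla\theta)H+O(\epsilon^{1/2})\quad\text{for }r\ge R.$$
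For a test function $S(z,a)$ of at most polynomial size in $1/R$, integration by parts gives
$$d\langle S\rangle+\langle S\rangle(d\phi-\Omega\,dt)=\big(\mathcal A[S]-\mathcal W[S]+o(q)\big)dt+\mathcal E[S]\cdot da, \tag{2.11}$$
where
$$\mathcal A[S]=\langle(\nabla_*^2-\Omega)S\rangle-\oint_{\partial\mathcal M}H\,\mathbf n\cdot\nabla_*S,\qquad \mathcal W[S]=\oint_{r=R}(SH_r-HS_r),$$
$$\mathcal E[S]=\langle(\nabla_a+\nabla_z)S\rangle+\int_{r>R}S(\nabla H+qH\nabla\theta)-\oint_{\partial\mathcal M}SH\,\mathbf n .$$
The choice $S=\mathcal H$, together with (2.5) and (2.9), shows that $|\phi-\int\Omega\,dt|_{11/12}=O(q)$.

Next let $\mathcal T=c\cdot\nabla_a\mathcal H$. It solves $\Delta\mathcal T=\Omega\mathcal T$ with Neumann conditions. It is odd under reflection in the line through $0$ and $a$, and $\mathcal T=c\cdot e_r/r+O(r\log r)$. We choose
$$S=\mathcal T+r^{-1}\operatorname{Re}\big[\bar c\,(r^{-iq}-1)e^{i\theta}\big]=\mathcal T-q\frac{\log r}r\,a\cdot e_r+O\Big(\frac{q^2\log^2r}r\Big).$$
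Let $\zeta$ be supported in $[t,t+1/q]$ and equal to $q$ except in transition intervals of unit length. Multiply (2.11) by $\zeta$ and integrate. Oddness and (2.9) give $\|\langle S\rangle\|=O(q)$. Since $\|\zeta'\|_{L^1}=O(q)$, the left side contributes $O(q^2)$. We now evaluate the three terms on the right.

Because $\nabla_*^2(r^{-1-iq}e^{i\theta})=0$, we have $|(\nabla_*^2-\Omega)S|\le Cq\log(4/r)/r$. We may therefore expand $\mathcal A[S]$ to first order in $q$ by dominated convergence. Green's formula then gives
$$\frac{\mathcal A[S]}q=\frac\pi2\omega|a|^2(1-2\log R)+2\int_{r>R}\mathcal T\,\nabla\theta\cdot\nabla\mathcal H-\oint_{\partial\mathcal M}\mathcal H\mathcal T\,\partial_{\mathbf n}\theta+o(1). \tag{2.12}$$

By (2.9), $\|\mathcal E[S]-\mathcal E^0\|=O(q\log^2R)$, where $\mathcal E^0$ is obtained by putting $q=0$, $S=\mathcal T$ and $H=\mathcal H$. The vector $\mathcal E^0-\pi c\log R$ is bounded in $C^1$ as a function of $a$. Differentiating $\int_{r>R}\mathcal T\mathcal H=0$ in the direction $c$ gives $\mathcal E^0\cdot c=-\int_{r>R}\mathcal T^2$. So (2.5) and (2.8) yield
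$$\int\zeta\,\mathcal E[S]\cdot da=\pi\log R\int\zeta\,c\cdot da+q\omega\Big(\int_{r>R}\mathcal T^2+\pi|a|^2\log R\Big)+o(q). \tag{2.13}$$
Here we used that $|a|$ varies by $o(1)$ on the support of $\zeta$.

Finally, let $\mu(t)$ be the value of $qH/g$ at $x=R$. Then $\|\mu-1\|=O(q)$. Expanding $e^{q\mathcal Pw}$ with (2.4) gives
$$\mathcal W[S]=\pi\mu\operatorname{Re}\big(\bar cR^{-iq}p(R,t)\big)+O(R^{3/4}).$$
Mollify $\mu\bar c$ on the time scale $R^2$. This changes it by $O(qR^{1/4})$ uniformly and by $o(q)$ in $C^{1/10}$. The mollified function has derivative $O(qR^{-7/4})$. Since $|p|\le CR^{-1/8}$, the change in $\mathcal W[S]$ is $o(q)$.

The last assertion of Lemma 2.3 applies to the real and imaginary parts of the resulting weight, because $V=O(q)$ and $E=o(q)$. Also $\sin\vartheta(R)=1+o(q)$. Undoing the mollification by (2.5), we get
$$\begin{aligned}\int\zeta\,\mathcal W[S]\,dt&=\frac\pi q\int\zeta\mu\operatorname{Re}\big(\bar aR^{-iq}da\big)+o(q)\\&=\frac\pi q\int\zeta\,a\cdot da+\pi\log R\int\zeta\,c\cdot da+o(q).\end{aligned} \tag{2.14}$$
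The last equality uses $\|\mu-1\|=O(q)$ and (2.8).

All explicit logarithms cancel when (2.12)–(2.14) are inserted in (2.11). We obtain (1.6) with
$$\mathcal D=\frac{\omega|a|^2}2+\frac1\pi\int_{\mathcal M}\mathcal T\big(\omega\mathcal T+2\nabla\theta\cdot\nabla\mathcal H\big)-\frac1\pi\oint_{\partial\mathcal M}\mathcal H\mathcal T\,\partial_{\mathbf n}\theta . \tag{2.15}$$
The singularities in the parenthesis cancel, and the integrand is $O(|a|^2/r)$. Thus $\mathcal D$ is continuous in $(|a|,\tau)$, and we may replace $\tau_\epsilon$ by $\tau$.

*Step 3: expansion at the centre.* Put $k_0=K_1(\kappa)/I_1(\kappa)$ and $k_1=-K_1'(\kappa)/I_1'(\kappa)$. The Neumann condition gives
$$\mathcal H=K_0(\kappa r)+k_0I_0(\kappa|z|)+k_1\kappa I_1(\kappa|z|)\,a\cdot z/|z|+O(|a|^2).$$
Hence $\omega(0)=\kappa^2(k_0+k_1)=\kappa/(I_1I_1')$. With $s=\kappa r$ and $X=K_1+k_1I_1$, we have to first order in $a$
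$$\mathcal T=\kappa X(s)\,c\cdot e_r,\qquad\nabla\theta\cdot\nabla\mathcal H=-\omega\kappa\frac{I_1(s)}{s^2}\,c\cdot e_r,\qquad\partial_{\mathbf n}\theta=-c\cdot e_r .$$
At $s=\kappa$ we have $X'=0$ and $X=1/(\kappa I_1')$, and $\mathcal H=1/(\kappa I_1)$ when $a=0$. So (2.15) gives
$$\lim_{a\to0}\frac{\mathcal D}{|a|^2}=\omega(0)\Big[\frac12+\frac1{\kappa^2}+\int_0^\kappa\Big(sX^2-\frac{2XI_1}s\Big)ds\Big].$$
A primitive of the integrand is $\frac12[(s^2+1)X^2-s^2X'^2]-(X'+X/s)I_0+XI_1$, and it tends to $1$ as $s\to0$. Using $I_0=I_1'+I_1/\kappa$, we find that the limit is $D(\kappa)$.

For $\kappa\ge3$ we have $I_1'\ge(1-1/\kappa)I_1$ and $I_1'^2>10$. The bracket in $D(\kappa)$ is then less than $\frac49+\frac1{18}-\frac12=0$. For $\kappa\le1$ we have $I_1\le\kappa I_1'$ and $I_1'^2<\frac12$, and the bracket is at least $\frac32$.

If $D(\kappa)\ne0$, choose $\varrho_1$ so that $\mathcal D$ has the sign of $D(\kappa)$ on $(0,\varrho_1]$, and take $\mathcal K=\{|a|\le\varrho_1\}$. On each time interval of length $1/q$, including the first, $|a|$ varies by $o(1)$. Iterating (1.6) proves both assertions. In the first case the tip never reaches $\partial\mathcal K$, so $T=\infty$. ∎

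## 3. Persistence of Spiral Cores

We first construct the core and collect linear estimates. We then prove the force balance under the assumption (2.4). Finally, we use it to improve (2.4).

### 3.1 The spiral core

We prove Lemma 2.1, and scale to $\epsilon=1$. With $k=-r\Phi'$ the equations are
$$f''+\frac{f'}r-\frac{1+k^2}{r^2}f+(1-f^2)f=0,\qquad k=\hat k:=\frac q{f^2}\int_0^rsf^2(1-f^2)\,ds. \tag{3.1}$$
Let $k$ be any continuous function with $0\le k\le\bar k:=\min(r,r^{1/6})$. For a large absolute constant $A$, the function $\exp(-Ar^{-5/3})$ is a subsolution of the first equation, and $1$ is a supersolution. Every solution between them has $rf'\to0$ at $0$ and at $\infty$. The largest and smallest solutions $f_1\ge f_2$ therefore satisfy $\int rf_1f_2(f_1^2-f_2^2)=0$, so they coincide.

It follows that $k\mapsto\min(\hat k,\bar k)$ is continuous and compact for locally uniform convergence. The Schauder–Tychonoff theorem gives a fixed point. As $q\to0$, we have $k\to0$ and $f\to f_0$ locally uniformly.

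For $r\le1$, $f$ is increasing, so $\hat k\le qr^2/2<\bar k$. For $r\ge1$ we have $1-f+|f'|=O(r^{-5/3})$, and hence $k'=O(r^{-2/3})$ almost everywhere. The maximum principle for the equation of $f'$, followed by local estimates, gives $|f'|+|f''|=O(r^{-5/2})$. Multiplying (3.1) by $rf$ and integrating, we obtain
$$\hat k=\tilde k+O(q/r),\qquad\tilde k=q\Big(c_q'+\int_1^r(1+k^2)\frac{ds}s\Big),$$
where $c_q'\to c_0$ by dominated convergence.

On the maximal interval $[1,r_*)$ where $\hat k<\bar k$, this implies $r(\arctan\tilde k)'=q+O(q^2/r)$. Hence $\arctan\tilde k=\vartheta+O(q^2/r)$ for some $c_q=c_q'+O(q)$. As long as $\vartheta\le\pi/2-q$, we get $k=\tan\vartheta+O(1/r)$. Moreover $k=O(q+q\log r)$ if $\vartheta\le\pi/4$, and $k=O(1/q)$ otherwise. In both cases $k<r^{1/6}/2$, so the truncation is inactive in the whole range.

Equation (3.1) now gives $1-f^2=O(1/(rg)^2)$ and $k'=O(1/(rg))$. This proves (2.1). The singularity of the bounded solution $U$ at the origin is removable. ∎

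### 3.2 Linear estimates and Liouville theorems

Write $Q_r=B_r\times(-r^2,0]$. The first lemma says that the amplitude is much smaller than the phase, and feeds back on it only weakly.

**Lemma 3.1. Local Estimate.** *Let $\epsilon\le Cr$, and let $m(x)>0$ satisfy $m+1/m+r|\nabla m|\le C$. Suppose that in $Q_{2r}$*
$$m(1-i\eta)W_t-\Delta W+2m\epsilon^{-2}(1+iq)\ell=F,\qquad\ell=\operatorname{Re}W,$$
$$[W]\le B,\qquad r|F|\le\Lambda B,\qquad r|\mathcal PF|\le B+\Lambda|\nabla\ell|,\qquad1\le\Lambda\le C(r/\epsilon)^{1/3}.$$
*Then, for small $q$, in $Q_r$,*
$$[\ell]\le C(\epsilon/r)^{3/4}\Lambda B .$$
*Moreover $W/r$, $\nabla W$ and $\ell/\epsilon$ have $C^{1/4,1/8}_{x,t}$ seminorms at most $CBr^{-1/4}$.*

**Proof.** Scale to $r=B=1$. The function $\psi=\mathcal PW$ solves
$$m(1-q\eta)\psi_t-\Delta\psi=\mathcal PF+m\eta(1+q^2)\ell_t. \tag{3.2}$$
Testing with a spatial cutoff bounds the oscillation in time of a mean of $\psi$. After subtracting an imaginary constant, we thus have $|W|\le C(1+\sup|\mathcal PF|)$.

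For $m=1$, $q=0$, the real system has symbol determinant
$$(s+|\xi|^2+2\epsilon^{-2})(s+|\xi|^2)+\eta^2s^2 .$$
For $\operatorname{Re}s\ge0$ its modulus is comparable to $(|s|+|\xi|^2)(|s|+|\xi|^2+\epsilon^{-2})$. The Marcinkiewicz multiplier theorem therefore bounds $W_t$, $\nabla^2W$ and $\epsilon^{-2}\ell$ in $L^{16}$ by $F$, uniformly in $\epsilon$. The estimate survives small $q$ and freezing of $m$. Applied to cutoffs of $W$, it gives
$$\|W\|_{W^{2,1}_{16}}+\epsilon^{-2}\|\ell\|_{L^{16}}\le C\Lambda\quad\text{in }Q_{7/4}.$$
Sobolev embedding on cylinders of radius comparable to $\epsilon$ yields, in $Q_{3/2}$,
$$|\ell|+\epsilon|\nabla\ell|\le C\Lambda\epsilon^{7/4},\qquad\|\ell\|_{C^{5/4,5/8}}\le C\Lambda\epsilon^{1/2}\le C. \tag{3.3}$$
This proves the claims on $\ell$. It also gives $|\mathcal PF|\le C$ in $Q_{3/2}$, so we may assume $|W|\le C$ there.

Now multiply $W$ by a cutoff supported in $Q_{3/2}$. This changes $\mathcal PF$ by a bounded term. Solve $m(1-q\eta)y_t-\Delta y=m\eta(1+q^2)\ell$ with zero data on the parabolic boundary. Scalar maximal regularity gives $\|y_t\|_{L^{16}}\le C\Lambda\epsilon^2$ and $\|y_t\|_{W^{2,1}_{16}}\le C\Lambda$. So $y_t$ also satisfies (3.3). By (3.2), $\psi-y_t$ is bounded in $W^{2,1}_{16}$. Since $W=(1+iq)\ell+i\psi$, the lemma follows. ∎

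Let $\mathcal L_0v=\Delta v+(1-|U_0|^2)v-2\operatorname{Re}(\bar U_0v)U_0$. We use two known facts [10, 18, 21]:

* The form $-\operatorname{Re}\int\bar v\,\mathcal L_0v$ is nonnegative on $H^2(\mathbb R^2,\mathbb C)$.
* The bounded solutions of $\mathcal L_0v=0$ form the real span $\mathcal Z$ of $iU_0,\partial_1U_0,\partial_2U_0$.

No nonzero element of $\mathcal Z$ lies in $L^2$. The operators
$$\Pi_kv(x)=\frac1\pi\int_0^{2\pi}\cos(ks)\,e^{-is}v(e^{is}x)\,ds$$
extract the $k$-th angular harmonic of $v/U$. They commute with the linearization at $U$, for every $q$. In parts (1) and (2) below, $[\,\cdot\,]$ is taken with $\epsilon=1$.

**Lemma 3.2. Liouville Theorems.**

1. *If $\mathcal L_0v=0$ and $[v/U_0]\le C\log r$ for $r\ge2$, then $v\in\mathcal Z$.*
2. *Let $(1-i\eta)v_t=\mathcal L_0v$ for $t\le0$. Suppose that for each $t_0\le0$ there is $v^0\in\mathcal Z$ such that, for $0\le t_0-t\le\max(1,r^2)$, we have $|v-v^0|\le C(1+r)^\alpha$, and $[(v-v^0)/U_0]\le Cr^{\alpha-1}$ if $r\ge2$. Then $v$ is a time-independent element of $\mathcal Z$.*
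3. *If $\psi$ solves the heat equation on $(\mathbb R^2\setminus\{0\})\times(-\infty,0]$ and $|\nabla\psi|\le Cr^{-\delta}$ with $0<\delta<1$, then $\nabla\psi=0$.*
4. *Let $\varpi=1$ in the subcritical case and $\varpi=\mathcal H^2$ in the critical case. Let $\varpi y_t=\operatorname{div}(\varpi\nabla y)$ off the tips, with Neumann conditions, and let $\nabla y=O(r^{-\delta})$, $\delta<1$, locally uniformly in time. Then $\int\varpi y$ is constant and the maximum principle holds. The $L^2(\varpi)$ distance of $y$ from its mean decays at least like $e^{-c_1t}$, with $c_1>0$ uniform on $\mathcal K$.*

**Proof.** (1) It suffices to treat each $\Pi_kv$. Write it as $U_0(\ell+i\psi)$. Then
$$\Delta\ell+2\frac{f_0'}{f_0}\ell_r-2f_0^2\ell=\frac{2\psi_\theta}{r^2},\qquad\Delta\psi+2\frac{f_0'}{f_0}\psi_r=-\frac{2\ell_\theta}{r^2}.$$
The maximum principle gives $\ell=O(r^{-1}\log r)$, so $\Delta\psi=O(r^{-9/4})$. Hence $\psi=c\log r+A\cdot x+O(1)$, and the remainder has gradient $O(r^{-5/4})$. Green's formula with $iU_0$ gives $c=0$, and with $\partial_jU_0$ it gives $A=0$. So $\Pi_kv$ is bounded and lies in $\mathcal Z$.

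(2) A time difference with small step annihilates $v^0$. By Lemma 3.1, each such difference improves the bounds at large $r$ by a factor $r^{-1/4}$. The eighth difference $y$ is therefore $O((1+r)^{\alpha-2})$, and so are its derivatives. Thus $y$ is bounded in $H^2$.

The bounded nonnegative quantity $e(t)=-\operatorname{Re}\int\bar y\mathcal L_0y$ satisfies $e'=-2\|y_t\|_{L^2}^2$ and $e\le C\|y_t\|_{L^2}$. It therefore tends to zero along a sequence $t\to-\infty$, and vanishes identically. Hence $y\in\mathcal Z\cap L^2=\{0\}$.

So $v$ is a polynomial in $t$. If its degree were positive, the leading coefficient would solve $\mathcal L_0v=0$ and be $O(r^{\alpha-2})$, hence zero. Now apply (1).

(3) The function $\psi$ is locally bounded, so the line $x=0$ is removable. Then $|\nabla\psi|\le Ce^{t\Delta}r^{-\delta}$ for every $t>0$. Let $t\to\infty$.

(4) Since $r\varpi|\nabla y|\to0$, the tips contribute nothing when the equation is tested with $1$, $y$ or $(y-\mathrm{const})_\pm$. The weight $\varpi$ is bounded below and lies in $L^2$. So the embedding $H^1\subset L^4$ gives the weighted Poincaré inequality. ∎

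### 3.3 Force balance

In this subsection we assume (2.4) and $\mathbf a(t)\in\mathcal K$ on $[0,T]$. Constants may depend on $M$. We put $B=r^{\alpha-1}/g$, and we extend $u$ to negative times by $u(t)=u^0$. Integration of (2.4) gives $|w|\le CrB$.

**Lemma 3.3. Frozen Coordinates.** *Fix $t_0\le T$. In the coordinate at $a(t_0)$ put $\tilde v=e^{-i\gamma(t_0)}u$ and $W=\log(\tilde v/U)$.*

1. *For $2\epsilon\le r\le2r_0$ and $0\le t_0-t\le r^2$, Lemma 3.1 applies to $W$ on cylinders of radius comparable to $r$, with bound $CB$ and $\Lambda=C/g$. Also $|W|\le CrB$. Outside the disks $r<r_0$, it applies to $\log u$ with bound $C\Gamma$ and $\Lambda=C\Gamma$.*
2. *The functions $\epsilon^{-\alpha}(\tilde v-U)(\epsilon x,t_0+\epsilon^2s)$ are locally bounded in $W^{2,1}_{64}$. If $t_0\ge\epsilon^2$, their derivatives of each order are locally bounded at $s=0$.*
3. *$|a|_{15/16}+|b|_{15/16}\le C$. For $t\ge\epsilon^2$, $|\dot a|\le C\epsilon^{\alpha-1}$ and $|\dot\gamma|\le C\epsilon^{\alpha-2}$.*

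**Proof.** (1) During the given times the tip moves by $O(r^{1+\alpha})$. So (2.1) and (2.4) give $[W]\le CB$. For $t>0$, $W$ solves the equation of Lemma 3.1 with
$$F=(2\nabla\log U+\nabla W)\cdot\nabla W+\frac{1+iq}{\epsilon^2}\Big[(m-1)(1-f^2)+m\big(2\ell-f^2(e^{2\ell}-1)\big)\Big].$$
By (2.1) and (2.2),
$$r|F|\le\frac{CB}g,\qquad r|\mathcal PF|\le C\Big(\frac qg+\frac\epsilon r\Big)B+\frac Cg|\nabla\ell|. \tag{3.4}$$
For $t<0$ the residual of $u^0$ must be added to $F$. Interpolation in (1.5) gives $|\nabla\operatorname{Re}w|\le C\epsilon\Gamma^2/r$. With (2.2), the residual is therefore $O(B/(rg))$, and its $\mathcal P$-part is $O(B/r)$.

The outer region is treated in the same way, with $U=1$. At $\partial\mathcal M$ we use even reflection in a conformal boundary chart.

(2) By (1) at $r=2\epsilon$, $\gamma$ varies by $O(\epsilon^\alpha)$ over times $O(\epsilon^2)$. So the rescaled functions are locally bounded. They solve a uniformly parabolic system with locally bounded right side, and interior estimates apply.

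(3) The zero is nondegenerate. So the bounds on $a$ and $\gamma$ follow from (2) and (2.4), and the bound on $b$ follows from (2.5). ∎

**Proof of Lemma 2.3.** *Step 1: averaging in time.* We work in the moving coordinate. Put $\ell=\operatorname{Re}w$ and
$$\mathcal Lw=\Delta w+2\nabla\log U\cdot\nabla w-2\epsilon^{-2}(1+iq)f^2\ell .$$
For $r\ge2\epsilon$ we have $m(1-i\eta)u_t/u=\mathcal Lw+\mathcal Q$, where
$$\mathcal Q=\nabla w\cdot\nabla w+\frac{1+iq}{\epsilon^2}\big[(m-1)(1-f^2e^{2\ell})-f^2(e^{2\ell}-1-2\ell)\big].$$
Lemma 3.3(1) gives $g|\mathcal{PQ}|+(\epsilon/r)^{1/3}g|\mathcal Q|\le Cr^{2\alpha-2}$. By the chain rule,
$$m\frac{u_t}u=w_t+i\dot\gamma-\dot b\cdot\nabla\log U+\dot P,\qquad\dot P=(m-1)(w_t+i\dot\gamma)+A\cdot\dot a .$$
Here $A$ collects the terms containing $\nabla w$ or $O(r)\nabla\log U$. Lemma 3.3 gives
$$|A|+r^{1/4}|A|_{1/8}\le CB,\qquad|w+i\gamma|_{1/8}\le Cr^{3/4}B$$
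on time intervals of length $r^2$. Since $\frac18+\frac{15}{16}>1$, (2.5) shows that $P$ varies by at most $Cr^{2\alpha}/g$ on such intervals. Comparing $P$ with its average over time $r^2$, we get
$$\Big|\int\zeta\,dP\Big|\le C\big(r^{-2}+\|\zeta'\|_{L^1}\big)\frac{r^{2\alpha}}g .$$
Also $|\int\zeta w_t\,dt|\le C\|\zeta'\|_{L^1}r^\alpha/g$.

To include the core, let $\xi$ equal $v-U$ for $r\le\epsilon$ and $Uw$ for $r\ge2\epsilon$, interpolated by a radial cutoff. The two expressions differ by $O(\epsilon^{2\alpha})$ in the overlap, with the corresponding bounds on derivatives. By Lemma 3.3(2),(3), all quadratic and curvature terms in the equation for $\xi$ are $O(\epsilon^{2\alpha-2})$ for $r\le2\epsilon$.

Put $\xi^1=\Pi_1\int\zeta\xi\,dt$ and $w^1=\xi^1/U$. Then $\xi^1(0)=0$. The projection removes $\dot\gamma$, and for $r\ge\epsilon$ we obtain
$$\mathcal Lw^1=-(1-i\eta)V\cdot\nabla\log U+\mathcal F,\qquad g|\mathcal{PF}|+(\epsilon/r)^{1/3}g|\mathcal F|\le Ch(r), \tag{3.5}$$
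where $h(r)=r^{2\alpha-2}+\|\zeta'\|_{L^1}r^\alpha$. For $r\le\epsilon$ the corresponding equation for $\xi^1$ holds with error $O(h(\epsilon))$. Note that $rh(r)+\int_0^Rh\le CE$ for $r\le R$.

*Step 2: the radial equation.* Put
$$\mathcal N=|V|+E+\sup_{r\le\epsilon}|\nabla\xi^1|+\sup_{\epsilon\le r\le R}\frac{g\,[w^1]}{\log(2r/\epsilon)} .$$
For $4\epsilon\le r\le R/2$, apply Lemma 3.1 to (3.5) with $\Lambda=C(r/\epsilon)^{1/3}$. For $R/2\le r\le R$, use Lemma 3.3(1) and the last term of $E$. In both cases
$$[\operatorname{Re}w^1]\le C\mathcal N(\epsilon/r)^{5/12}\log^2(r/\epsilon)\le C\mathcal N(\epsilon/r)^{1/3}. \tag{3.6}$$
From now on $Y,p$ denote time averages against $\zeta$. Apply $\mathcal P$ to (3.5), and use (2.1), (3.6) and $\Delta g=-q^2g/r^2$. With $\tilde V=(1-q\eta)V$, this gives
$$Y''+\frac{Y'}r-\frac{(1+iq)^2}{r^2}Y=\frac{i\tilde Ve^{-i\vartheta}}r+O\Big(h+\frac{\mathcal N}r\Big(\frac\epsilon r\Big)^{1/3}\Big).$$
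The left side equals $e^{i\vartheta}(e^{-i\vartheta}p)'$. Without the error term, $p=i\tilde V\sin\vartheta/q$ is a solution. Hence $d=p-i\tilde V\sin\vartheta/q$ satisfies, for $\varrho\ge4$ and $\varrho\epsilon\le r\le R$,
$$|d(r)|\le|d(\varrho\epsilon)|+CE+C\mathcal N\varrho^{-1/3}. \tag{3.7}$$

*Step 3: the core.* We recover $Y$ from $(r^{1+iq}Y)'=r^{1+iq}p$. Use (3.6) and (3.7), and fix $\varrho$ so large that the last term of (3.7) can be absorbed. Then
$$\mathcal N\le C\Big(|V|+E+\sup_{r\le\varrho\epsilon}|\nabla\xi^1|\Big).$$
Suppose that $\mathcal N/(|V|+E)\to\infty$ along a sequence with $R/\epsilon\to\infty$. Then a subsequence of $\xi^1(\epsilon x)/(\epsilon\mathcal N)$ converges in $C^1_{\rm loc}$ to a nonzero solution of $\mathcal L_0v=0$. By Lemma 3.2(1), and since $\Pi_1v=v$, it is a combination of $\partial_1U_0$ and $\partial_2U_0$. But $v(0)=0$, so $v=0$, a contradiction. Hence $\mathcal N\le C(|V|+E)$, and (3.7) with $\varrho=4$ proves (2.6).

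For the last assertion, pass to a subsequence such that $V/q\to V_0$ and $\xi^1(\epsilon x)/(\epsilon q)\to v$. Then $\mathcal L_0v=-V_0\cdot\nabla U_0$. Green's formula with $\partial_jU_0$ on $B_\varrho$ gives
$$\lim_{\epsilon\to0}\frac{p(\varrho\epsilon)}q=\frac{iV_0}{2\pi}\int_{B_\varrho}|\nabla U_0|^2+o(1)=iV_0(\log\varrho+c_0)+o(1)\qquad(\varrho\to\infty).$$
On the other hand, $\sin\vartheta(\varrho\epsilon)/q\to\log\varrho+c_0$. Divide (3.7) by $q$, let $\epsilon\to0$ and then $\varrho\to\infty$. This gives $d(R)=o(q)$. ∎

### 3.4 Persistence: all bounds improve

We prove Lemma 2.2. By (1.5) and (2.2), the initial data satisfy the first three bounds of (2.4) with a fixed constant. Near the tips they do so with the additional small factor $\rho^{1-\alpha}\log^2(1/\rho)$. The choice of coordinate $x$ is irrelevant here, since it changes $[w]$ by $O(r/g)$.

Fix a larger $M$. Let $T$ be the largest time up to which (2.4) holds and $\mathbf a(t)\in\mathcal K$. In the following steps, $t_\epsilon\le T$ is arbitrary and we pass to subsequences freely.

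*Step 1: the tips.* Let $\|\zeta\|_{L^1}\le1$ and $\|\zeta'\|_{L^1}\le r^{-2}$, where $r\le1$ and $r/\epsilon$ is large. Apply (2.6) with $R=\min(r,r_0)$. Since $\sin\vartheta(R)/q\asymp\log(R/\epsilon)$, we obtain
$$\Big|\int\zeta\,db\Big|\le\frac{Cr^{\alpha-1}}{\log(r/\epsilon)}. \tag{3.8}$$
Let $0\le t'<t\le t'+1$. For dyadic $r\le|t-t'|^{1/2}$, take smooth averages of $b$ over $[t'+r^2/2,t'+r^2]$ and over $[t-r^2,t-r^2/2]$. The differences of successive averages, and of the two largest ones, have the form $Cr^2\int\zeta\,db$. Sum (3.8) down to $r\asymp\epsilon$ and use Lemma 3.3(3) below that scale. This gives
$$|b(t)-b(t')|\le\frac{C|t-t'|^{15/16}}{\log(2+|t-t'|^{1/2}/\epsilon)}. \tag{3.9}$$
In particular $|b|_\delta\le C_\delta/L$ for $\delta<15/16$. Since $da=e^{-\varphi(a)}db$, (2.5) transfers (3.9) to $a$. This proves assertion (2). Assertion (1) follows from Lemma 3.3(1) and (2.1).

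*Step 2: the core scale.* The rescaled functions in Lemma 3.3(2), with $t_0=t_\epsilon$, converge locally with their gradients to a solution $v$ of $(1-i\eta)v_s=\mathcal L_0v$ for $s\le0$. This includes negative original times, where the limit is a fixed element of $\mathcal Z$.

Changing the freezing time by $O(\epsilon^2)$ changes the limit by an infinitesimal phase shift and translation, that is, by an element of $\mathcal Z$. So Lemma 3.3 gives the hypotheses of Lemma 3.2(2), and $v\in\mathcal Z$. Our normalization says that $v(0)=0$ and that $v/U_0$ is real at $x=1$. Hence $v=0$.

Thus the first two bounds of (2.4) hold with $o(1)$ in place of $M$ where $r=O(\epsilon)$. Also the tip moves by $o(\epsilon^{1+\alpha})$ in times $O(\epsilon^2)$. Together with (3.9), this improves the last bound of (2.4) by a factor $o(1)$.

*Step 3: intermediate scales.* Let $r_\epsilon\to0$ and $r_\epsilon/\epsilon\to\infty$. By Lemmata 3.3 and 3.1,
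$$g(r_\epsilon)\,r_\epsilon^{-\alpha}\,W(r_\epsilon x,t_\epsilon+r_\epsilon^2s)\to i\psi(x,s)$$
with gradients, locally for $x\ne0$ and $s\le0$, where $\psi$ is real. Since $q/g(r_\epsilon)\to0$, (3.2) and (3.4) show that $\psi$ solves the heat equation. At negative original times it is constant.

By (3.9) the tip moves by $o(r_\epsilon^{1+\alpha})$ in times $O(r_\epsilon^2)$. So the frozen and moving gradients have the same limit, and $|\nabla\psi|\le M|x|^{\alpha-1}$ for all $s\le0$. Lemma 3.2(3) gives $\nabla\psi=0$. Together with the amplitude bound of Lemma 3.1, this shows that $[w]=o(r^{\alpha-1}/g)$ at $r=r_\epsilon$.

*Step 4: the scale of the surface.* Let $\mathbf a(t_\epsilon)\to\mathbf a$. By Step 1 the tips are at rest in the limit, on bounded time intervals. Lemmata 3.3 and 3.1 provide compactness for $\chi$, and show that the amplitude terms in (2.3) vanish in the limit.

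In the subcritical case, $g(r_0)\chi(\cdot,t_\epsilon+s)$ converges modulo constants to a function $\mathcal H+\Omega s+y$. In the critical case, $q\chi(\cdot,t_\epsilon+s)$ converges modulo constants to a function $\log\mathcal H+\Omega s+\log y$. Since $\mathcal M$ is simply connected, $y$ is single-valued. By (2.3), it solves the equation of Lemma 3.2(4) after the initial time.

Let $\mathsf w$ be a positive weight that near the tips equals $r^{\alpha-1}$ in the subcritical case and $r^{\alpha-1}/(\tau-\log r)$ in the critical case. By (2.4), $|\nabla y|\le C\mathsf w$ in the first case and $|\nabla\log y|\le C\mathsf w$ in the second.

If $t_\epsilon\to\infty$, then $y$ is defined for all $s\le0$. It is bounded, because its mean is conserved. So it is constant by Lemma 3.2(4). This proves assertion (3).

If $t_\epsilon$ stays bounded, we need a bound independent of $M$. For the rest of this step all constants have this property. By (1.5), we may normalize $y$ so that it is initially bounded in $W^{1,\infty}$, and bounded below by a positive constant in the critical case. The maximum principle preserves the upper and lower bounds. Local estimates give $|\nabla y|\le C(r_1)$ at distance at least $r_1$ from the tips.

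The equation $y_s=\Delta_{\mathcal M}y+\nabla\log\varpi\cdot\nabla y$ holds across the tips in the sense of distributions, and $|\nabla\log\varpi|\le C/(r\log(1/r))$ near them. The gradient of the Neumann heat kernel, integrated over unit time, is $O(1/\mathrm{dist})$. Also
$$\int_{|x'|<r_1}\frac{\mathsf w(x')\,dx'}{|x'|\,|x-x'|}\le C\mathsf w(x).$$
Duhamel's formula over times at most one therefore gives
$$\sup\frac{|\nabla y|}{\mathsf w}\le C(r_1)+\frac C{\log(1/r_1)}\sup\frac{|\nabla y|}{\mathsf w}.$$
The supremum is finite, so for small $r_1$ it is bounded independently of $M$.

*Conclusion.* By Steps 2–4 there is $M_0$, independent of $M$, such that the first three bounds of (2.4) hold on $[0,T]$ with $M_0+o(1)$ in place of $M$. The last bound holds with a factor $o(1)$. Choose $M>2M_0$. For small $\epsilon$ all bounds are then strict. The solution is bounded, so it can be continued, and it is continuous in $C^1$. Hence either $T=\infty$ or $\mathbf a(T)\in\partial\mathcal K$. ∎
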